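# Uniqueness in law for degenerate diffusions with smooth coefficients on manifolds with corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a diffusion operator with smooth coefficients on an orthant, or on any manifold with corners, has a well-posed martingale problem whenever it satisfies the boundary conditions necessary for existence. No ellipticity and no strict positivity of the boundary drift is assumed. This settles uniqueness in law for polynomial diffusions on all such state spaces. We also show that the statement fails on general closed sets, even with $C^\infty$ coefficients.

## 1. Introduction

Consider
$$L=\sum_{i,k}a_{ik}(x)\partial_i\partial_k+\sum_i b_i(x)\partial_i,\qquad a(x)\succeq0 .$$
On $\mathbb R^d$, smooth coefficients give uniqueness however degenerate $a$ is, because $a^{1/2}$ is locally Lipschitz (Freidlin, Phillips–Sarason; see [SV, Thm 5.2.3]). On the orthant $[0,\infty)^d$ this argument already fails for $a(x)=x$. Existence from every point of the orthant requires
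$$a_{ii}=0\quad\text{and}\quad b_i\ge0\qquad\text{on }\{x_i=0\},\tag{1}$$
see [FL, Thm 5.1]. We ask whether (1) and smoothness imply uniqueness.

**Previous results.** The multidimensional results I know of need nondegeneracy or special structure.

* Athreya–Barlow–Bass–Perkins [ABBP], Bass–Perkins [BP1], Epstein–Mazzeo [EM] and Pop [P] assume that the rescaled matrix $a_{ik}/\sqrt{x_ix_k}$ is strictly positive definite up to the boundary.
* Dawson–Perkins [DP], Bass–Perkins [BP2] and Kliem [K] treat catalytic branching networks. There $a$ is diagonal with prescribed zeros, the relevant drifts point strictly inward, and the most degenerate corners are excluded. Xiong–Xu [XX] prove pathwise uniqueness for cyclic networks under a strong-drift condition.
* Ethier [E] and Cerrai–Clément [CC] treat particular covariances from population genetics.
* For *polynomial diffusions* ($a$ quadratic, $b$ affine), moments need not determine the law. Filipović–Larsson [FL, §4] prove uniqueness when $a$ grows linearly on the state space, in dimension one, and for certain triangular systems. This leaves the general case unresolved even on the orthant. With jumps, uniqueness can fail [KK].

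The perturbative results in the first two items allow rougher coefficients than we do.

**New results.** A manifold with corners has smoothly compatible charts onto relatively open subsets of $[0,\infty)^d$. Differentiability is understood up to the boundary.

**Theorem 1.** *Let $E$ be a manifold with corners. Suppose that in each chart $L$ has coefficients $a\in C^5$, $b\in C^3$ satisfying $a\succeq0$ and (1). Then from every point of $E$ the martingale problem for $L$ has exactly one continuous $E$-valued solution up to explosion.*

**Corollary 2.** *Let $E\subset\mathbb R^n$ be a closed submanifold with corners. Suppose a polynomial diffusion, or any SDE with $C^5$ covariance and $C^3$ drift, has an $E$-valued solution from every point of $E$. Then $E$-valued solutions are unique in law.*

This covers $[0,1]^m\times\mathbb R_+^n\times\mathbb R^k$, simplices, domains with smooth boundary, and their products.

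Theorem 1 also gives weak uniqueness for
$$dX_i=b_i(X)\,dt+\sqrt{2X_i\alpha_i(X)}\,dB_i$$
with arbitrary smooth $\alpha_i\ge0$ and smooth $b$ satisfying (1). Thus all smooth catalytic networks are well posed from every initial point. For smooth coefficients, this answers the question in [BP2, §1] about starting at the corner.

Some condition on the state space is needed.

**Theorem 3.** *There are a closed set $E\subset\mathbb R^7$ and an operator $L$ with $C^\infty(\mathbb R^7)$ coefficients, with $a\succeq0$ on $E$, such that an $E$-valued solution exists from every point of $E$ but uniqueness in law fails.*

We make no claim about pathwise uniqueness, or about polynomial diffusions on sets with worse singularities than corners.

**Method.** The proof shares an identity with the regularity theory for the Cox–Ingersoll–Ross semigroup in Lombardo's thesis [L, Ch. 2], which is joint with Alfonsi and builds on [A]. That semigroup is a Poisson mixture. Differentiating it in $x$ therefore amounts to taking a forward difference in the Poisson index, which is harmless at $x=0$ whether or not the Feller condition holds.

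A general $L$ has no such representation. We observe two solutions through Poisson counts of intensity $\lambda X$ and measure how well the counts distinguish them. The growth of this quantity can be offset by decreasing $\log\lambda$ at speed $O(\log\lambda)$. For a fixed positive time the resolution then still tends to infinity. This last step resembles Yudovich's uniqueness argument.

## 2. Reduction to a stability estimate

Let $K=[0,3]^d$, and let $d_1$ be the Wasserstein distance.

**Proposition 4.** *Let $L$ be as in Theorem 1 on $[0,\infty)^d$, with $a,b$ vanishing outside $[0,1]^d$. There are $t_0,\varepsilon,C>0$ such that the marginals of any two solutions started in $K$ satisfy*
$$d_1(P_t,P_t')\le C\,d_1(P_0,P_0')^{\varepsilon/9},\qquad t\le t_0 .$$

For such an $L$, extend the coefficients to $\mathbb R^d$ by $a(x^+)$ and $b(x^+)$. They are bounded and continuous, so there is a measurable family of solutions $(Q_x)$ [SV, Thms 6.1.7 and 12.2.3]. By (1), $L(x_i^-)^3\le0$, so solutions started in the orthant stay there. Solutions do not move outside $[0,1]^d$, so those started in $K$ stay in $K$.

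**Proof of Theorem 1 from Proposition 4.** In the setting of the proposition, iteration in time shows that the initial law determines all one-dimensional marginals. This implies uniqueness in law [EK, Thm 4.4.2].

In general, each point has a chart onto a relatively open subset of $[0,1)^d$. Multiply $L$ by a nonnegative smooth cutoff supported in the chart and equal to $1$ near the point. The resulting operator satisfies the hypotheses of the proposition. Finally, a martingale problem that agrees locally with well-posed ones is well posed up to explosion ([SV, §§6.6, 10.1], [EK, §4.6]). ∎

**Proof of Corollary 2.** Choose local coordinates in which $E$ is $[0,\infty)^d\times\{0\}$. Apply the necessary condition (1) to the functions $x_i$ for $i\le d$, and to $\pm x_j$ for $j>d$. Along $E$, the generator then involves only the first $d$ variables and satisfies (1). Theorem 1 applies. ∎

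In Sections 3–5, $L$ is as in Proposition 4. Constants in $\lesssim$ and $O(\cdot)$ depend only on $d,a,b$, and on the order of a moment where one appears.

## 3. The Poisson observation

Let $\varepsilon\in(0,1/6]$ be a constant fixed in Section 5. Let $R$ be large, and let
$$\lambda=e^\tau,\qquad \varepsilon R^2/2\le\tau\le\varepsilon R^2 .$$
Let $\nu$ be a probability measure on $K$ that charges $(0,3]^d$, and let $f:K\to[-1,1]$ be measurable.

Take $X\sim\nu$, and an independent $\theta\in\mathbb R^d$ with density $w(\theta)\propto e^{-R^2|\theta|_1}$. Put $\lambda_i=\lambda e^{\theta_i}$. Given $(X,\theta)$, let $Y_1,\dots,Y_d$ be independent Poisson variables with means $\lambda_iX_i$. Write $\langle\cdot\rangle$ for conditional expectation given $(\theta,Y)$, and set
$$\pi(j;m)=e^{-m}\frac{m^j}{j!},\qquad \psi(x)=\prod_i\pi(Y_i;\lambda_ix_i),\qquad g=\langle f(X)\rangle=\frac{\nu(f\psi)}{\nu(\psi)} .$$
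Let $J_i:K\to K$ replace $x_i$ by $\min(2x_i+1/\lambda,\,3)$. Define
$$D=\mathbb E g^2,\qquad \mathcal J=\sum_i\int\sum_Y g^2\,\nu(\psi\circ J_i)\,w\,d\theta,$$
$$\mathcal L=\int\sum_Y\nu\big((2fg-g^2)L\psi\big)\,w\,d\theta .$$
Differentiation under these sums and integrals is justified by $|g|\le1$, the Poisson tails and the exponential tails of $w$.

**Proposition 5 (main inequality).** *There is $C_1$ such that, for all large $R$ and all such $\tau,\nu,f$,*
$$\mathcal L\le C_1\big(R^2\,\partial_\tau D+R^2\mathcal J+R^6/\lambda\big).$$

**Proof of Proposition 4 from Proposition 5.** Put $\rho=C_1R^2$, $\tau(t)=\varepsilon R^2-\rho t$ and $t_0=\varepsilon/(8dC_1)$.

Construct an auxiliary process as follows. With probabilities $\frac14,\frac14,\frac12$ it begins by following $P$, following $P'$, or resting at $(2,\dots,2)$. It carries $d$ independent Poisson clocks of rate $\rho$. When clock $i$ rings at time $t$, the process jumps by $J_i$, with $\lambda=e^{\tau(t)}$, and continues according to $(Q_x)$.

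Its law $\nu_t$ charges $[2,3]^d$ and dominates $\frac14e^{-d\rho t}(P_t+P_t')$. Hence
$$\mu_t:=\tfrac14e^{-d\rho t}(P_t-P_t')=f_t\nu_t\qquad\text{with }|f_t|\le1 .$$
For smooth $\varphi$,
$$\tfrac{d}{dt}\mu_t(\varphi)=\mu_t(L\varphi)-d\rho\,\mu_t(\varphi),\qquad \tfrac{d}{dt}\nu_t(\varphi)=\nu_t(L\varphi)+\rho\sum_i\nu_t(\varphi\circ J_i-\varphi).$$

Let $\Phi(t)=\int\sum_Y\mu_t(\psi)^2/\nu_t(\psi)\,w\,d\theta$ be the value of $D$ for $(\tau(t),\nu_t,f_t)$. By Proposition 5,
$$\Phi'=\mathcal L-d\rho D-\rho\mathcal J-\rho\,\partial_\tau D\le C_1R^6e^{-\varepsilon R^2/2}.$$

Suppose $d_1(P_0,P_0')\le e^{-R^2}$. At time $0$ we have $\Phi(0)\le\mathbb E|g|=\mu_0(\varphi_0)$, where $\varphi_0=\int\sum_Y(\operatorname{sgn}g)\,\psi\,w\,d\theta$ has Lipschitz constant $O(\lambda)$. Thus $\Phi(0)\lesssim e^{(\varepsilon-1)R^2}$, and $\Phi(t)\lesssim R^6e^{-\varepsilon R^2/2}$ for $t\le t_0$.

Put $y_i=Y_i/\lambda_i$. For a $1$-Lipschitz function $\varphi$ on the orthant bounded by $3\sqrt d$,
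$$|\mu_t(\varphi)|\le|\mathbb E\,g\varphi(y)|+\mathbb E|X-y|\lesssim\Phi(t)^{1/2}+\lambda^{-1/2}.$$
Since $e^{d\rho t}\le e^{\varepsilon R^2/8}$, we obtain $d_1(P_t,P_t')\lesssim R^3e^{-\varepsilon R^2/8}$.

If $P_0=P_0'$, let $R\to\infty$. Otherwise we may assume that $d_1(P_0,P_0')$ is small, and we choose $R$ with $e^{-R^2}=d_1(P_0,P_0')$. ∎

## 4. Conditional estimates

Put $\delta=50dR/\sqrt\lambda$. Then $\delta\le1$ and $\lambda\delta^2\asymp R^2$. Define
$$F=f(X)-g,\qquad \xi_i=X_i-y_i,\qquad \bar x_i=\langle X_i\rangle,$$
$$z_i=\sqrt{y_i+\delta^2},\qquad r_i=\delta/z_i\le1,\qquad \zeta_i=\sqrt{\bar x_i+y_i+\lambda^{-3}} .$$

Let $\Delta_i$ be the forward difference in $Y_i$. For bounded $h$, the Poisson kernel satisfies
$$\sum_Yh\,\partial_i\psi=\lambda_i\sum_Y(\Delta_ih)\,\psi,\qquad x_i\partial_i\psi=\partial_{\theta_i}\psi=-\lambda_i(x_i-y_i)\psi .\tag{2}$$
By Bayes' formula,
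$$\gamma_i:=\Delta_ig=\frac{\langle F\xi_i\rangle}{\bar x_i},\qquad \Delta_i(2fg-g^2)=2F\gamma_i-\gamma_i^2 .\tag{3}$$

### 4.1 Good observations

Let $H_i=|\sqrt{Y_i}-\sqrt{\lambda_iX_i}|$, $H=\max_iH_i$ and $W=1+H/R$. Chernoff's bound and the inequality $j\log(j/m)-j+m\ge(\sqrt j-\sqrt m)^2$ give $\mathbb P(H_i>u)\le2e^{-u^2}$. Hence $\mathbb Ee^{H^2/2}\le3d$, and
$$\mathcal G=\{|\theta|_\infty\le1,\ \langle e^{H^2/2}\rangle\le e^{R^2}\}\quad\text{satisfies}\quad\mathbb P(\mathcal G^c)\le4de^{-R^2}.\tag{4}$$

*Unless stated otherwise, pointwise estimates below are made on $\mathcal G$.*

On $\mathcal G$ we have $\langle H^2\rangle\le2R^2$, $\langle W^m\rangle\lesssim1$ and $\langle\mathbf 1_{W>3}\rangle\le e^{-R^2}\le\lambda^{-6}$. Since $|\sqrt{X_i}-\sqrt{y_i}|\le H\sqrt{e/\lambda}$, it follows that
$$|\langle\xi_i\rangle|\le\frac{\delta z_i}{10d},\qquad \zeta_i\lesssim z_i\lesssim1,\qquad |\xi_i|\lesssim\delta W\sqrt{X_i+y_i}\lesssim\delta z_iW^2 .\tag{5}$$
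Splitting according to whether $W\le3$ gives the first bound in
$$\langle(X_i+y_i)W^m\rangle\lesssim\zeta_i^2,\qquad \langle|\xi_i|W^m\rangle\lesssim\min(\delta\zeta_i,\zeta_i^2)\lesssim r_i\zeta_i^2 .\tag{6}$$
The second follows from the first, from (5), and from $|\xi_i|\le X_i+y_i$. For the final inequality, consider $y_i\le\delta^2$ and $y_i>\delta^2$ separately.

### 4.2 Covariances are controlled by $\partial_\tau D$

Draw further conditionally independent Poisson variables $Z_i$ with means $\ell_iX_i$, where $\ell_i=\lambda_i(e^{1/R^2}-1)$. On $\mathcal G$ we have $\ell_i\asymp\delta^{-2}$. Let
$$g'=\mathbb E[f(X)\mid\theta,Y,Z],\qquad \omega^2=\langle(g'-g)^2\rangle .$$
Since $Y+Z$ is a sufficient statistic, $\mathbb E\omega^2=D(\tau+R^{-2})-D(\tau)$.

Write $D(\tau)=\int w(\theta)D_0(\theta+\tau\mathbf 1)\,d\theta$. The function $D_0$ is nondecreasing in each variable, since raising an intensity adds observations. Also $w(\theta-s\mathbf 1)\le e^dw(\theta)$ for $0\le s\le R^{-2}$. Therefore $D'(\tau+s)\le e^dD'(\tau)$ for such $s$, and
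$$R^2\,\mathbb E\omega^2\le e^d\,\partial_\tau D .\tag{7}$$

Put $V_l=\xi_l/(\delta z_l)$. The letter $U$ denotes any polynomial in $V$ of degree at most two with bounded $(\theta,Y)$-measurable coefficients.

**Lemma 6.** $|\langle FU\rangle|\lesssim\omega$ *and* $|\langle F\xi_iU\rangle|\lesssim\delta\zeta_i\omega$.

*Proof.* For a polynomial $Q(x)$, form $\hat Q$ by replacing each $x_i^m$ with $Z_i(Z_i-1)\cdots(Z_i-m+1)/\ell_i^m$. Given $(X,\theta,Y)$, the variable $\hat Q$ has mean $Q(X)$ and second moment
$$\sum_{m\in\mathbb N^d}\frac{(\partial^mQ(X))^2\,X^m}{m!\,\ell^m}.$$
This follows by comparing coefficients in the one-dimensional identity
$$\mathbb E\big[(1+s/\ell)^Z(1+s'/\ell)^Z\big]=e^{(s+s')x+ss'x/\ell}.$$
Consequently
$$|\langle FQ(X)\rangle|=|\langle(g'-g)\hat Q\rangle|\le\omega\langle\hat Q^2\rangle^{1/2}.$$

We have $X_l/\ell_l\lesssim\delta^2z_l^2W^2$. For $Q=U$, the second moment is therefore bounded by a constant times a power of $W$. For $Q=\xi_iU$, it is bounded by a constant times $\delta^2(X_i+y_i)$ times a power of $W$. Apply (6). ∎

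### 4.3 The error budget

Set
$$v_i=-\lambda_i\zeta_i\gamma_i,\qquad \Omega=R^2(\omega+\delta)+\sum_i\big(\delta|v_i|+R|\gamma_i|\big).$$

**Lemma 7.** $\mathbb E[\Omega^2;\mathcal G]\lesssim R^2\partial_\tau D+R^2\mathcal J+R^6/\lambda$.

*Proof.* We have $\delta^2v_i^2+R^2\gamma_i^2\lesssim R^2G_i$, where $G_i=(1+Y_i+\lambda_i\bar x_i)\gamma_i^2$. By (7), it suffices to prove
$$\mathbb E[G_i;\mathcal G]\lesssim R^2\mathbb E\omega^2+\mathcal J+\lambda^{-2}.$$

Where $\lambda_i\bar x_i\ge(1+Y_i)/4$, we have $\zeta_i^2\lesssim\bar x_i$. Then (3) and Lemma 6 give $G_i\lesssim\lambda\delta^2\omega^2\lesssim R^2\omega^2$.

On the rest of $\mathcal G$, Markov's inequality shows that the event
$$B_i=\{|\theta|_\infty\le1,\ \lambda_iX_i\le(1+Y_i)/2\}$$
has conditional probability at least $1/2$. So it remains to bound $\mathbb E[(1+Y_i)\gamma_i^2;B_i]$.

On $B_i\cap\{X_i>1\}$ we have $H_i>R$. By Cauchy–Schwarz this part contributes $O(\lambda e^{-R^2/2})=O(\lambda^{-2})$.

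If $X_i\le1$, the map $J_i$ changes the Poisson mean $m=\lambda_iX_i$ to $m'=2m+e^{\theta_i}$. For $m\le(1+j)/2$ and $|\theta_i|\le1$,
$$\pi(j;m')\gtrsim(2/\sqrt e)^j\,\pi(j;m),\qquad \pi(j+1;m')\gtrsim\frac{\pi(j;m')}{j+1}.$$
As $2>\sqrt e$, both left sides are $\gtrsim(1+j)\pi(j;m)$. Since $\gamma_i^2\le2g(Y)^2+2g(Y+e_i)^2$, this part contributes $O(\mathcal J)$. ∎

## 5. Proof of the main inequality

### 5.1 The coefficients in square-root coordinates

By (1) and $a\succeq0$, we can write $a_{ii}=x_i\alpha_i$ and $a_{ik}=x_ix_kc_{ik}$ for $i\ne k$. Here $\alpha_i\ge0$ and $c_{ik}$ are $C^3$ with compact support. Choose $C_0\ge0$ such that $\beta_i=b_i+C_0x_i\ge0$.

For $z\in\mathbb R^d$, write $z^2=(z_1^2,\dots,z_d^2)$ and define, for $i\ne k$,
$$A_{ii}=\alpha_i(z^2),\qquad A_{ik}=z_iz_kc_{ik}(z^2),$$
$$T_{lii}=z_l(\partial_l\alpha_i)(z^2),\qquad T_{lik}=z_lz_iz_k(\partial_lc_{ik})(z^2).$$
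Off the coordinate hyperplanes, $A_{ik}=a_{ik}(z^2)/(z_iz_k)$ for all $i,k$. Thus $A\succeq0$ on *all* of $\mathbb R^d$.

A nonnegative matrix function on $\mathbb R^d$ with bounded second derivatives has a Lipschitz square root, with a constant depending only on that bound [SV, Thm 5.2.3]. Hence
$$\sigma=(A+\delta^2I)^{1/2}$$
is $C^1$ in $z$, with derivative bounded uniformly in $\delta$. The scalar case of the same theorem, together with the definitions, gives
$$|T_{lii}|\lesssim\min(z_l,\sqrt{\alpha_i}),\qquad |T_{lik}|\lesssim z_lz_iz_k\ \ (i\ne k),\qquad |z_l\partial_l\beta_i|\lesssim\sqrt{\beta_i}.\tag{8}$$
Here and below, coefficients without an argument are evaluated at the observed point $z$ of Section 4, or at $z^2$.

Let $A^\circ$ be the off-diagonal part of $A$. As bilinear forms,
$$\partial_{z_l}A(u,u')=2T_l(u,u')+\frac{u_l(A^\circ u')_l+u_l'(A^\circ u)_l}{z_l}.\tag{9}$$
Since $X-z^2=\xi-\delta^2\mathbf 1$, Taylor's formula gives, for $\varphi\in\{\alpha_i,c_{ik},\beta_i\}$,
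$$\varphi(X)=\varphi+\sum_l(\partial_l\varphi)\,\xi_l+\delta^2U+O(\delta^3W^6).\tag{10}$$

### 5.2 Scores and the integrand

Define
$$\eta_i=-\lambda_i\xi_i/z_i,\qquad s_i=\langle\eta_i\rangle,\qquad p_i=\langle F\eta_i\rangle,\qquad q_{ik}=\langle F(\eta_i-s_i)(\eta_k-s_k)\rangle .$$
Let $\nabla_i=z_i^{-1}\partial_{\theta_i}$, taken at fixed $Y$. Then $\nabla_i\psi(X)=\eta_i\psi(X)$ and $|\nabla_iz_i|\le\frac12$. Differentiating conditional expectations gives, everywhere,
$$\nabla_i\log\nu(\psi)=s_i,\qquad \nabla_ig=p_i,\qquad \nabla_kp_i=q_{ik}+\mathbf 1_{i=k}\,O(|p_i|/z_i).\tag{11}$$
By (3), (5) and Lemma 6,
$$p_i=\frac{\bar x_i}{z_i\zeta_i}v_i,\qquad |p_i|\le1.05\,|v_i|,\qquad \delta|p|\lesssim\Omega,\qquad |s|\lesssim\lambda\delta,\qquad |q|\lesssim\lambda\Omega .\tag{12}$$

We have $\mathcal L=\mathbb EI$ with $I=\sum_iI_i+\sum_{i,k}I_{ik}$, where, for $i\neq k$,
$$I_i=\lambda_i\langle b_i(X)(2F\gamma_i-\gamma_i^2)\rangle,$$
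$$I_{ii}=-\lambda_i^2\langle\alpha_i(X)\,\xi_i(2F\gamma_i-\gamma_i^2)\rangle,$$
$$I_{ik}=-2z_iz_kp_i\langle F\eta_kc_{ik}(X)\rangle-(\partial_{\theta_i}\log w)\,\lambda_k\langle c_{ik}(X)X_k(2F\gamma_k-\gamma_k^2)\rangle .$$
The first two formulas follow from (2) and (3). For the third, write $x_ix_k\partial_i\partial_k\psi=\partial_{\theta_i}\partial_{\theta_k}\psi$, integrate by parts in $\theta_i$, and apply (2) to the term containing $\partial_{\theta_i}w$.

**The bad set.** Everywhere we have $|f|\le1$, $X\in K$, $z_i\ge\delta\ge\lambda^{-1/2}$, $\sigma\succeq\delta I$ and $R\le\lambda$. Hence $I$, and each of the finitely many expressions integrated in §5.4, is bounded everywhere by
$$C\big(\lambda e^{|\theta|_1}(1+|Y|)\big)^{m_0}$$
for an absolute exponent $m_0$. By (4) and Cauchy–Schwarz, their expectations over $\mathcal G^c$ are $O(\lambda^{2m_0}e^{-R^2/2})$. We fix $\varepsilon=1/(4m_0+6)$, which makes these contributions $O(1/\lambda)$.

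The negative terms in $I$ will control the two quantities
$$N=|\sigma p|,\qquad S=\Big(\sum_i\alpha_ir_i^2v_i^2\Big)^{1/2}.$$
We write $\mathrm{Err}$ for any term that is $O\big((N+S+\Omega)\Omega\big)$ on $\mathcal G$.

### 5.3 Pointwise estimates

**Drift terms.** Since $\langle X_i(2F\gamma_i-\gamma_i^2)\rangle=\bar x_i\gamma_i^2\ge0$, replacing $b_i$ by $\beta_i$ can only increase $I_i$. By (8), (10) and Lemma 6,
$$|\langle F\beta_i(X)\rangle|\lesssim\delta\sqrt{\beta_i}\,\omega+\delta^2(\omega+\delta),\qquad \langle\beta_i(X)\rangle\ge\beta_i/2-C\delta^2 .$$
Completing the square gives
$$I_i\le C\lambda\delta^2\big((\omega+\delta)^2+\gamma_i^2\big)\le C\Omega^2 .\tag{13}$$

**Off-diagonal terms.** Writing $X_k=\xi_k+y_k$, we get from (6), (10) and Lemma 6 that
$$|\langle Fc_{ik}(X)X_k\rangle|\lesssim\delta\zeta_k(\omega+\delta).$$
Since $|\partial_{\theta_i}\log w|\le R^2$, the second term of $I_{ik}$ is
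$$O\big(R^2\delta|v_k|(\omega+\delta)+R^2v_k^2/\lambda\big)=O(\Omega^2).$$
Insert (10) in the first term of $I_{ik}$. The last two terms of (10) contribute $O(|p|\lambda\delta^3(\omega+\delta))=O(\Omega^2)$. Hence
$$I_{ik}=-2A_{ik}p_ip_k+2\sum_l\lambda_l^{-1}T_{lik}\,p_i\langle F\eta_k\eta_l\rangle+\mathrm{Err}.\tag{14}$$

**Diagonal terms.** Write $\alpha_i(X)=\alpha_i+\tilde\alpha$. The constant part contributes exactly
$$-\alpha_i\lambda_i^2(\bar x_i+y_i)\gamma_i^2=-\alpha_iv_i^2+O(\Omega^2).$$
The rest contributes
$$2\lambda_i\frac{v_i}{\zeta_i}\langle F\xi_i\tilde\alpha\rangle+\frac{v_i^2}{\zeta_i^2}\langle\xi_i\tilde\alpha\rangle .$$
By (8) and (10), $|\tilde\alpha|\lesssim\delta(\sqrt{\alpha_i}+\delta)W^6$. By (6), the second summand is therefore $O(r_iv_i^2\delta(\sqrt{\alpha_i}+\delta))=\mathrm{Err}$.

In the first summand, the last two terms of (10) contribute $O(\lambda\delta^3|v_i|(\omega+\delta))=\mathrm{Err}$. For the linear term, (8) and Lemma 6 give
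$$\Big|\sum_l(\partial_l\alpha_i)\langle F\xi_i\xi_l\rangle\Big|\lesssim\sqrt{\alpha_i}\,\delta^2\zeta_i\omega .$$
Also
$$\frac{v_i}{\zeta_i}-\frac{p_i}{z_i}=\Big(1-\frac{\bar x_i}{z_i^2}\Big)\frac{v_i}{\zeta_i}=O\Big(\frac{r_i|v_i|}{\zeta_i}\Big).$$
So replacing $v_i/\zeta_i$ by $p_i/z_i$ costs $O(S\Omega)$, and
$$I_{ii}=-\alpha_iv_i^2+2\sum_l\lambda_l^{-1}T_{lii}\,p_i\langle F\eta_i\eta_l\rangle+\mathrm{Err}.\tag{15}$$

**Comparing $v$ with $p$.** Let $\kappa_i=\langle\xi_i\rangle/z_i^2$, so that $|\kappa_i|\le r_i/(10d)$. We claim that
$$(2-3\kappa_i)\,p_i^2\le(1-r_i^2/2)\,v_i^2 .\tag{16}$$
Drop the index, and put $u_0=y/z^2=1-r^2$ and $u=\bar x/z^2=u_0+\kappa$. By (12),
$$2p^2\le\frac{2u^2}{u+u_0}\,v^2=\Big(u_0+\frac{3\kappa}2+\frac{\kappa^2}{2(u+u_0)}\Big)v^2 .$$
The last fraction is at most $r^2/10$. To see this, use $u+u_0\ge\frac12$ when $r^2\le\frac12$, and $u+u_0\ge|\kappa|$ otherwise. Multiplying by $1-3\kappa/2\ge0.85$ proves (16).

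It follows that
$$-\sum_l\alpha_lv_l^2\le-2\sum_l\alpha_lp_l^2-\frac{S^2}2+3\sum_l\kappa_l\alpha_lp_l^2 .$$
By (9),
$$\alpha_lp_l^2=z_lT_l(p,p)-\tfrac12z_l\,\partial_{z_l}A(p,p)+p_l(Ap)_l .$$
We multiply by $3\kappa_l$, sum over $l$, and treat the three terms in turn.

* In the first term, $\kappa_lz_l=-s_l/\lambda_l$.
* The second term gives $O(\delta|p|N)$, because $|\kappa_lz_l|\le\delta$ and $\partial A=(\partial\sigma)\sigma+\sigma\,\partial\sigma$.
* Since $|(Ap)_l|\le\sqrt{\alpha_l}\,N$, the third term gives at most $SN/3\le(S^2+N^2)/6$.

Now add (13)–(15), using $A(p,p)=N^2-\delta^2|p|^2$ and $\langle F\eta_k\eta_l\rangle=q_{kl}+s_kp_l+s_lp_k$. With $\tilde T_{lik}=e^{-\theta_l}T_{lik}$, we obtain on $\mathcal G$
$$I\le-N^2-\frac{S^2}3+\mathcal K+\mathrm{Err},\tag{17}$$
where
$$\mathcal K=\frac1\lambda\sum_{l,i,k}\tilde T_{lik}\big(2p_iq_{kl}+2s_kp_ip_l-s_lp_ip_k\big).$$

### 5.4 The remaining term

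The pointwise bound on $\mathcal K$ is too large by a factor $1/\delta$, so we integrate by parts in $\theta$. Write $\varphi\simeq\varphi'$ if
$$|\mathbb E(\varphi-\varphi')|\lesssim\mathbb E[(N+S+\Omega)\Omega;\mathcal G]+1/\lambda .$$
We show that $\mathcal K\simeq0$.

The pair $(\theta,Y)$ has density $w\,\nu(\psi)$. For the functions $\varphi(\theta,Y)$ used below, integrating $\partial_{\theta_m}\big(w\,\nu(\psi)\varphi/z_m\big)$ gives
$$\mathbb E[(\nabla_m+s_m+\chi_m)\varphi]=0,\qquad \chi_m=\frac{\partial_{\theta_m}\log w}{z_m}+\frac{y_m}{2z_m^3}=O(\lambda\delta r_m).\tag{18}$$

**Step 1: removing $s$.** Apply (18) with $m=k$ to $\tilde T_{lik}p_ip_l/\lambda$, and with $m=l$ to $\tilde T_{lik}p_ip_k/\lambda$. By (11), all resulting terms that contain neither $s$ nor $q$ are
$$O\big(|p|^2/\lambda+\delta r_m|T_{lik}||p_i||p|\big).$$
By (8), $r_m|T_{lik}|\lesssim\delta$, except possibly when $m=k=i$. In that case it is $\lesssim r_i\sqrt{\alpha_i}$. So all these terms are $\mathrm{Err}$.

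Since $\tilde T_{lik}$ is symmetric in $i,k$, we get
$$\mathcal K\simeq\frac2\lambda\sum\tilde T_{lik}(p_iq_{kl}-p_lq_{ik})=\frac2\lambda\sum B_{lik}\,p_lq_{ik},\qquad B_{lik}=\tilde T_{ilk}-\tilde T_{lik}.\tag{19}$$

**Step 2: $B$ contains a factor $\sigma$.** Express $T_l$ through (9) in the trilinear form $B(u,u',u'')$. The terms $u_lu_l'(A^\circ u'')_l$ cancel. What remains consists of terms containing $\partial A=(\partial\sigma)\sigma+\sigma\,\partial\sigma$, together with
$$\sum_l\frac{e^{-\theta_l}u_l''}{2z_l}\big(u_l(A^\circ u')_l-u_l'(A^\circ u)_l\big)=\sum_l\frac{e^{-\theta_l}u_l''}{2z_l}\,u^\top[\Pi_l,\sigma^2]u' .$$
Here $\Pi_l$ is the projection on the $l$th coordinate.

At points with $z_l=0$, the matrix $A$ commutes with $\Pi_l$, and so does $\sigma$. Since $\sigma$ is Lipschitz, $\|[\Pi_l,\sigma]\|\lesssim z_l$. Using $[\Pi_l,\sigma^2]=[\Pi_l,\sigma]\sigma+\sigma[\Pi_l,\sigma]$, we conclude that
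$$|B(u,u',u'')|\lesssim|\sigma u||u'||u''|+|u||\sigma u'||u''|+|u||u'||\sigma u''| .$$

Let
$$\Sigma=\sigma\otimes I\otimes I+I\otimes\sigma\otimes I+I\otimes I\otimes\sigma,\qquad M=\Sigma^{-1}B .$$
In an orthonormal eigenbasis of $\sigma$, the bound on $B$ gives $|M|\lesssim1$. Moreover $\|\Sigma^{-1}\|\le1/\delta$, and $|\nabla B|\lesssim1$ by (8). Therefore
$$\nabla M=\Sigma^{-1}\big(\nabla B-(\nabla\Sigma)M\big)=O(1/\delta).$$

**Step 3: moving $\sigma$ onto $p$.** Insert
$$B_{lik}=\sum_m(\sigma_{lm}M_{mik}+\sigma_{im}M_{lmk}+\sigma_{km}M_{lim})$$
in (19). The first part is $O(N|q|/\lambda)=\mathrm{Err}$.

Since $q$ is symmetric, the other two parts are sums of terms $\lambda^{-1}M'p_l(\sigma q)_{mk}$, where $M'$ is an entry of $M$. By (11) and $|\sigma_{mk}|\le\sqrt{\alpha_k}+\delta$,
$$(\sigma q)_{mk}=\nabla_k(\sigma p)_m+O\big(|p|+\sqrt{\alpha_k}\,|p_k|/z_k\big).$$
Because $1/\lambda\le\delta^2$, the remainder contributes $O(\Omega^2+S\Omega)$. Finally, (18) gives
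$$\lambda^{-1}M'p_l\,\nabla_k(\sigma p)_m\simeq-\lambda^{-1}(\sigma p)_m\,(\nabla_k+s_k+\chi_k)(M'p_l).$$
By (12), the right side is
$$O\big(\lambda^{-1}N\,(|p|/\delta+|q|+\lambda\delta|p|)\big)=O(N\Omega).$$
Thus $\mathcal K\simeq0$.

### 5.5 Conclusion

Taking expectations in (17),
$$\mathcal L\le\mathbb E\big[-N^2-S^2/3+C(N+S+\Omega)\Omega\,;\mathcal G\big]+C/\lambda\le C\,\mathbb E[\Omega^2;\mathcal G]+C/\lambda .$$
Lemma 7 completes the proof of Proposition 5, and hence of Theorem 1. ∎

## 6. Proof of Theorem 3

We alternate between two oscillating modes, in the manner of Pliś's counterexamples to unique continuation.

Use coordinates $(t,x,y)\in\mathbb R\times\mathbb R^2\times\mathbb C^2$, with the components of $x$ and $y$ indexed by $\{0,1\}$. Write $[k]=k\bmod2$, and let
$$E_k(x)=\exp(\mathrm i\,2^kx_{[k]})\,e_{[k]}\in\mathbb C^2 .$$
Split $I_k=[\frac1{k+1},\frac1k]$ into three equal parts. Let $\chi_k^j(t)$ increase smoothly from $0$ to $1$ in the interior of the $j$th part. Choose all these functions as rescaled copies of one function.

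Put $M_1=1$ and $M_{k+1}=e^{-k^2}M_k$. For $t\in I_k$, define
$$\phi(t,x)=M_{k+1}\Big((1-\chi_k^3)\,E_{k+1}+\chi_k^1\,e^{k^2(2\chi_k^2-1)}E_k\Big).$$
Set $\phi=0$ for $t\le0$ and $\phi=E_1$ for $t\ge1$. Let
$$L_0=\partial_t+\sum_{j=0,1}\epsilon_j(t)\,\partial_{x_j}^2,\qquad \epsilon_j=\sum_{[k]=j}2k^24^{-k}(\chi_k^2)'\ge0 .$$

Checking each third of $I_k$ gives
$$L_0\phi=B\phi,\qquad \epsilon_j\,\partial_{x_j}\phi=C_j\phi ,$$
where, on $I_k$,
$$B=e^{-k^2}\big((\chi_k^1)'\,E_kE_{k+1}^*-(\chi_k^3)'\,E_{k+1}E_k^*\big),\qquad C_j=\mathrm i\,2^k\epsilon_j\,e_je_j^* .$$
Set $B=C_j=0$ for $t\notin(0,1)$. On $I_k$, every derivative of $\phi,\epsilon_j,B,C_j$ decays faster than any power of $1/k$. So all these functions are $C^\infty$.

Identify $\mathbb C^2$ with $\mathbb R^4$ and define
$$L=L_0+(By)\cdot\nabla_y+\sum_j\Big(2(C_jy)\cdot\nabla_y\,\partial_{x_j}+\epsilon_j\,(\partial_{x_j}\phi\cdot\nabla_y)^2\Big).$$
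Let $E=\{y=\phi\}\cup\{y=-\phi\}$. For smooth $u$ and either sign, the chain rule gives
$$L_0\big[u(t,x,\pm\phi)\big]=(Lu)(t,x,\pm\phi).$$

Thus the diffusion matrix of $L$ is nonnegative on $E$, and the lift of the $L_0$-diffusion to either graph solves the martingale problem for $L$. This gives a solution from every point of $E$. From the origin it gives two solutions, and at time $1$ they lie on the disjoint sets $\{y=E_1(x)\}$ and $\{y=-E_1(x)\}$. ∎
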